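\documentclass[reqno]{amsart}
\usepackage{amsmath, amssymb}
\usepackage{enumerate}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand\E{{\mathbb E}}
\newcommand\R{{\mathbb R}}
\newcommand\Z{{\mathbb Z}}
\newcommand\PP{{\mathbf P}}
\newcommand\EE{{\mathbf E}}
\newcommand\1{{\mathbf 1}}
\newcommand\BB{{\mathcal B}}
\newcommand\CC{{\mathcal C}}
\newcommand\e{\epsilon}
\newcommand\La{\Lambda}
\newcommand\s{\sigma}

\begin{document}
\title[A critical point for the random field Ising functional]
{A critical point for the random field Ising functional in dimension 3 and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Ising functional on $\Z^d$, $d\ge3$, with an independent
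Gaussian field of mean $H$ and strength $\theta$, at any temperature below the
critical temperature of the pure model, zero included. We show that its phase
diagram contains a critical point $(\theta_*,H_*)$. Correlations decay
exponentially for all $\theta>\theta_*$ and all $H$, and the correlation length
of the infinite volume state diverges at least as a power along points which
tend to $(\theta_*,H_*)$. In $d=3$ this is the usual second moment correlation
length. We do not prove that $H_*=0$. For $H=0$ we show that at the transition
either the correlation length is unbounded or a third phase coexists with the
two magnetized ones.
\end{abstract}

\maketitle

\section{Introduction}

A two-phase material with frozen impurities is modelled by an energy in which a
term penalizing interfaces competes with a random bulk term of strength
$\theta$. Changing the phase in a region of diameter $L$ costs about $L^{d-1}$
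and may gain about $\theta L^{d/2}$. On these grounds Imry and Ma \cite{IM}
predicted that any amount of disorder leaves a single phase when $d\le2$, and
that two phases survive weak disorder when $d\ge 3$.

The case $d\le2$ is now well understood. Uniqueness was proved by Aizenman and
Wehr \cite{AW} for the random field Ising model, and by Dirr and Orlandi
\cite{DO} for the minimizers of a continuum functional with a double-well
potential. For the Ising model, Ding and Xia \cite{DX} and Aizenman, Harel and
Peled \cite{AHP} showed that correlations decay exponentially for every
$\theta>0$.

In $d\ge3$ the number of phases depends on $\theta$. We study this case for the
Ising model, the sharp interface lattice counterpart of the functional in
\cite{DO}. Coexistence at weak disorder is due to Imbrie \cite{Im} and Bricmont
and Kupiainen \cite{BK}; see \cite{DZ} for a short proof and \cite{DLX} for all
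temperatures below the critical one. Exponential decay holds at strong disorder,
see \cite{CJN, AP}, and above the critical temperature of the pure model
\cite{DSS}.

What happens between these regimes? Is there a critical point, at which the
material becomes correlated over arbitrarily long distances, or do phases appear
and disappear only through first order transitions? The order of the transition
was long debated, see for instance \cite{YN}, and simulations now support a
critical point \cite{FM}. To our knowledge its existence has not been proved in
three dimensions. For the pure model it follows from Simon's inequality
\cite{Si}, which is not available when the field takes both signs. Lengths
defined through finite size effects, as in \cite{CCFS}, do not decide the
question. For example, the depth to which a boundary condition is felt also
diverges at a first order transition, where the correlation length inside each
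phase may stay bounded.

Here we show that a critical point exists. We work with the averaged truncated
correlation $G(x)$ of the {\em infinite volume} state. In $d=3$ we prove that
$\sum_x|x|^2G(x)/\sum_xG(x)$ is unbounded as $\theta$ decreases to the largest
value at which exponential decay fails for some mean field $H$. We also obtain
a substitute for Simon's theorem: outside a countable set of values of $H$,
finiteness of $\sum_x|x|^2G(x)$ implies exponential decay. In general dimension
the second moment is replaced by any moment of order $p>d-\frac32$.

The {\em proof} has three steps. We first show that a uniform field $\delta$
overcomes any boundary condition at distance $\delta^{-2}$, whatever the
disorder. It is then enough to show that the set where the infinite volume
states at $H+\delta$ and $H-\delta$ disagree has no long paths. This set is
sparse, but its range of dependence is infinite. The second and main step
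controls the dependence by $G$. When the field far from a box of side $r$ is
continuously resampled, the state in the box changes through flips of connected
sets $S$. Such a set contributes $|S|^2$ to $\sum_xG(x)$, but only $|S|^{1/2}$
to the rate of flips, because the increments of the field on $S$ are
independent. Since $|S|\ge r$, the state in the box is decoupled from the
distant field up to an error
\begin{equation}\label{heur}
C\,r^{\,d-\frac32-p}\sum_x(1+|x|^p)G(x).
\end{equation}
A union bound over the sites of a surface would have $d-1$ in place of
$d-\frac32$, and would give no decay for $d=3$, $p=2$. In the third step
\eqref{heur} is the error term in a quadratic recursion for crossing
probabilities.

Several tools come from earlier work. The representation by two independent
copies is that of \cite{AHP}, which builds on van den Berg \cite{vdB} and
Sheffield \cite{Sh}. Lemma \ref{fsc} is a version of the finite size criterion
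of \cite{AP, AHP}, and playing a small uniform field against the number of
disagreements on a surface is central in \cite{AP, DX}. The resampling uses an
inequality of Maurey and Pisier \cite{Pi}. The recursion is modelled on the one
Gou\'er\'e \cite{Go} used for Boolean percolation.

\section{Notations and Results}

\subsection{The functional}
Let $d\ge3$. We write $|x|$ for the maximum norm and
$\La_r=\{x\in\Z^d:|x|\le r\}$. Connectedness refers to nearest neighbour edges.
Let $\{g_x\}_{x\in\Z^d}$ be independent standard Gaussian variables, let $\E$ be
the mean with respect to them, and let $\BB_\La$ be the $\sigma$-algebra
generated by $\{g_x:x\in\La\}$. The external field is
\[
h_x=H+\theta g_x,\qquad \theta>0,\quad H\in\R .
\]
For finite $\La\subset\Z^d$ and $\s\in\{-1,1\}^{\Z^d}$ the functional is
\begin{equation}\label{functional}
\mathcal H_\La(\s,h)=-\sum_{\{x,y\}\cap\La\ne\emptyset}\s_x\s_y
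-\sum_{x\in\La}h_x\s_x ,
\end{equation}
where the first sum runs over edges. We fix an inverse temperature
$\beta\in(0,\infty]$. For $\beta<\infty$, $\mu^\zeta_{\La,h}$ is the probability
measure proportional to $e^{-\beta\mathcal H_\La}$ on configurations equal to
$\zeta$ outside $\La$. For $\beta=\infty$ it is the limit of these measures.
Almost surely this is the point mass at the unique minimizer of
\eqref{functional} with boundary condition $\zeta$. The critical inverse
temperature of the model with $h=0$ is denoted by $\beta_c$.

A {\em state} is an infinite volume Gibbs measure. For $\beta=\infty$ this means
a measure on configurations whose energy cannot be lowered by changing finitely
many spins. By the FKG inequality, $\mu^\zeta_{\La,h}$ is stochastically
increasing in $\zeta$ and $h$. Hence $\mu^+_{\La,h}$ decreases and
$\mu^-_{\La,h}$ increases with $\La$, and every state lies between the limits
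$\mu^-_h$ and $\mu^+_h$. These two states are translation covariant: a shift of
the field shifts the state. For $\beta=\infty$ they are the minimal and the
maximal infinite volume minimizer. Set
\[
m^\pm(\theta,H)=\E[\mu^\pm_h(\s_0)],\qquad
b_L(\theta,H)=\tfrac12\,\E\big[\mu^+_{\La_L,h}(\s_0)-\mu^-_{\La_L,h}(\s_0)\big].
\]

\begin{defin}
The point $(\theta,H)$ is {\em regular} if $b_L(\theta,H)$ decays exponentially
in $L$.
\end{defin}

At a regular point the state is almost surely unique, and we drop the
superscripts $\pm$. The correlation function of $\mu^\pm_h$ is
\begin{equation}\label{G}
G^\pm(x)=\theta^{-1}\,\E[g_x\,\mu^\pm_h(\s_0)]\in[0,\theta^{-1}].
\end{equation}
For $\beta<\infty$, Gaussian integration by parts gives
$G^\pm(x)=\beta\,\E[\mu^\pm_h(\s_0;\s_x)]$, where $\mu(\cdot\,;\cdot)$ is the
covariance. Formula \eqref{G} also makes sense for $\beta=\infty$. Throughout we
fix
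\[
p>d-\tfrac32,\qquad \kappa=p-d+\tfrac32>0 .
\]
In $d=3$ one may take $p=2$. The susceptibility, the $p$-th moment and the
correlation length of order $p$ are
\[
\chi^\pm=\sum_xG^\pm(x),\quad K^\pm_p=\sum_x(1+|x|^p)G^\pm(x),\quad
\xi^\pm_p=\Big(\frac1{\chi^\pm}\sum_x|x|^pG^\pm(x)\Big)^{1/p},
\]
with $\xi^\pm_p=\infty$ if $K^\pm_p=\infty$. By Markov's inequality at least
half of $\chi^\pm$ comes from $|x|\le2\xi^\pm_p$. Therefore
\begin{equation}\label{Kxi}
K^\pm_p\le C\theta^{-1}(1+\xi^\pm_p)^{d+p}.
\end{equation}
Positive constants $c,C$ may change from line to line. In the lemmas and
propositions they depend only on $d$, $p$, a lower bound for $\beta$ and an
upper bound for $\theta$.

\subsection{The critical point}
Our main theorem concerns the edge of the region of exponential decay.

\begin{thm}\label{main}
Let $d\ge3$ and $\beta\in(\beta_c,\infty]$. There are $\theta_*\in(0,\infty)$
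and $H_*\in\R$, which do not depend on $p$, and $c=c(d,p,\beta)>0$ such that
\begin{itemize}
\item for $\theta>\theta_*$ every point $(\theta,H)$ is regular, and
$\sup_HK_p(\theta,H)<\infty$;
\item $b_L(\theta_*,H_*)\ge cL^{1-d}$ for all $L\ge1$;
\item for all small $t>0$, with $\delta=t|\log t|$,
\begin{equation}\label{div}
\sup_{|H-H_*|\le\delta}\xi_p(\theta_*+t,H)\ \ge\
c\,\delta^{-\frac{\kappa}{(d+\kappa)(d+p)}} .
\end{equation}
\end{itemize}
In particular, for $d=3$ the second moment correlation length $\xi_2$ of the
unique state is unbounded near $(\theta_*,H_*)$.
\end{thm}

The next result holds everywhere in the phase diagram. Its first part says that
a small jump of the magnetization forces a large correlation length.

\begin{thm}\label{simon}
Let $d\ge3$, $\beta\in(0,\infty]$ and $\theta>0$.
\begin{enumerate}[(i)]
\item For every $H$, either $m^+=m^-$ or
$m^+-m^-\ge c\,\max(1,K_p^+,K_p^-)^{-d/\kappa}$. The constant is uniform for
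bounded $\theta$.
\item For all but countably many $H$, the point $(\theta,H)$ is regular if and
only if $\xi^+_p(\theta,H)<\infty$.
\end{enumerate}
\end{thm}

For $H=0$ symmetry gives $m^-=-m^+$ and $G^-=G^+$. Let
$\theta_c=\sup\{\theta:m^+(\theta,0)>0\}$.

\begin{thm}\label{zero}
Let $d\ge3$ and $\beta\in(\beta_c,\infty]$. Then $0<\theta_c\le\theta_*$, and at
least one of the following holds.
\begin{itemize}
\item $\xi^+_p(\theta,0)$ is unbounded in every neighbourhood of $\theta_c$.
\item $m^+(\theta_c,0)>0$, and at $(\theta_c,0)$ there is a third translation
covariant state. It has mean magnetization zero, and almost surely it is not a
mixture of $\mu^+_h$ and $\mu^-_h$. For $\beta=\infty$ it is a third covariant
minimizer.
\end{itemize}
\end{thm}

\begin{rem}
These results fall short of the full conjectured picture. One expects that
$(\theta_*,H_*)=(\theta_c,0)$, that the magnetization vanishes there, and that
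$\chi$ itself diverges. We prove none of these three statements, and the
exponent in \eqref{div} is far from the expected one. Critical points at
$H\ne0$, attached to a first order transition at $H=0$, do occur in mean field
theory for other laws of the field \cite{Ah}. Our argument does not exclude
this scenario.
\end{rem}

\begin{rem}\label{lro}
The hypothesis $\beta>\beta_c$ enters only through the following known fact: for
$d\ge3$ and $\beta\in(\beta_c,\infty]$, one has $m^+(\theta,0)>0$ for all small
$\theta>0$. See \cite[Theorem 1.1]{DLX} for $\beta<\infty$ and \cite{Im, DZ} for
$\beta=\infty$.
\end{rem}

\section{Finite volume states}

In this section we reduce regularity to a crossing estimate for infinite volume
states. The finite volume identities and inequalities are derived for
$\beta<\infty$, and pass to the limit $\beta\to\infty$.

Given measures $\mu,\mu'$ on configurations, let $\PP_{\mu,\mu'}$ be the law of
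three independent objects: $\s$ with law $\mu$, $\s'$ with law $\mu'$, and a
Bernoulli bond percolation $\omega$ with parameter $1-e^{-4\beta}$. We write
$\EE$ for the corresponding mean and set
\[
s=\tfrac12(\s+\s'),\qquad \tau=\tfrac12(\s-\s').
\]
An edge $\{x,y\}$ is {\em open} if it belongs to $\omega$ and
$\tau_x=\tau_y\ne0$. Let $O$ be the set of open edges. The {\em clusters} are
the components of $\{\tau\neq0\}$ under open edges. On a cluster $S$ the
function $\tau$ has a constant sign $\tau_S$. A {\em positive path} is a path of
open edges on which $\tau=1$. The existence of a positive path between two sets
is increasing in $\s$ and decreasing in $\s'$.

Take $\mu=\mu^\zeta_{\La,h}$ and $\mu'=\mu^{\zeta'}_{\La,h+\delta}$ with a
constant $\delta\ge0$, and consider only the edges which meet $\La$. We have
\[
\s_x\s_y+\s'_x\s'_y=2s_xs_y+2\tau_x\tau_y,\qquad
h_x\s_x+(h_x+\delta)\s'_x=(2h_x+\delta)s_x-\delta\tau_x .
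\]
So, given $s$, the field $\tau$ is an Ising model on $\{s=0\}$ with coupling $2$
and uniform field $-\delta$. The pair $(\tau,O)$ is its Edwards--Sokal coupling
\cite{ES}, with weight
\begin{equation}\label{ES}
(e^{4\beta}-1)^{|O|}\,e^{-\beta\delta\sum_{x\in\La}\tau_x}\,
\1\{\tau_x=\tau_y\text{ for all }\{x,y\}\in O\}.
\end{equation}
Given $(s,O)$, the clusters contained in $\La$ have independent signs. Each is
positive with probability at most $\frac12$, and exactly $\frac12$ if
$\delta=0$. For $\delta=0$ it follows that
\begin{equation}\label{arm}
\tfrac12\big(\mu(\s_0)-\mu'(\s_0)\big)\le
\PP_{\mu,\mu'}(\text{a positive path joins $0$ to }\La^c),
\end{equation}
with equality when $\zeta=+$ and $\zeta'=-$.

Let $A_r(z)$ be the event that a positive path inside $z+\La_{2r}$ joins
$z+\La_r$ to $\{x:|x-z|=2r\}$. Write $A_r=A_r(0)$ and
\[
\pi_L(\theta,H)=\E\big[\PP_{\mu^+_{\La_{3L},h},\,\mu^-_{\La_{3L},h}}(A_L)\big],
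\qquad \e_1=(4d)^{-13^d}.
\]

\begin{lem}\label{fsc}
For $L\ge1$ we have $\pi_L\le CL^{d-1}b_{L-1}$. If $\pi_L\le\e_1$, then
$b_N\le2^{4-N/L}$ for all $N$.
\end{lem}

\begin{proof}
On $A_L$, some $x$ with $|x|=L$ is joined by a positive path to the complement
of $x+\La_{L-1}$. Condition on the spins outside this box. By monotonicity and
the equality case of \eqref{arm}, the averaged probability of this event is at
most $b_{L-1}$. This gives the first claim.

For the second we may assume $n:=\lfloor N/L\rfloor-3\ge1$. Take
$\mu=\mu^+_{\La_N,h}$, $\mu'=\mu^-_{\La_N,h}$, and suppose that a positive path
joins $0$ to $\La_N^c$. Apply the map $x\mapsto L\lfloor x/L\rfloor$
coordinatewise to the path and erase loops. The first $n$ vertices form a
self-avoiding path in $L\Z^d$ starting at $0$. For each of them, $A_L(z)$ occurs
and $z+\La_{3L}\subset\La_N$.

There are at most $(2d)^n$ such paths. Each contains at least $n/13^d$ vertices
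whose boxes $z+\La_{3L}$ are disjoint. Given everything outside one of these
boxes, the probability of $A_L(z)$ is at most its value under the boundary
conditions $(+,-)$ on that box. These upper bounds are independent functions of
the field, each with mean $\pi_L$. By \eqref{arm},
$b_N\le(2d)^n\e_1^{n/13^d}=2^{-n}$.
\end{proof}

\begin{cor}\label{reg}
\begin{enumerate}[(i)]
\item The non-regular points form a bounded, relatively closed subset of
$(0,\infty)\times\R$. On it $\pi_L>\e_1$ and $b_L\ge cL^{1-d}$ for all $L\ge1$.
\item At a regular point $G$ decays exponentially. If $(\theta,H)$ is regular
for every $H$, then $\sup_HK_p(\theta,H)<\infty$ and
\begin{equation}\label{fd}
m(\theta,H_2)-m(\theta,H_1)=\int_{H_1}^{H_2}\chi(\theta,H)\,{\rm d}H .
\end{equation}
\end{enumerate}
\end{cor}

\begin{proof}
By Lemma \ref{fsc}, a point is regular if and only if $\pi_L<\e_1$ for some $L$.
Now $\pi_L$ is the integral of a fixed bounded function against a Gaussian
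density, so it is continuous in $(\theta,H)$. Thus the regular set is open, and
the exponential bound on $b_N$ is locally uniform on it. Moreover
\[
\pi_1\le Cb_0=C\,\E[\phi(h_0)],\qquad
\phi(a)=\tfrac12\big[\tanh\beta(a+2d)-\tanh\beta(a-2d)\big].
\]
The function $\phi$ is bounded, integrable and vanishes at infinity. Hence
$\pi_1\to0$ as $\theta+|H|\to\infty$. This proves (i). By compactness it also
shows that the bound on $b_N$ is uniform in $H$ when $(\theta,H)$ is regular for
every $H$.

Let $X_N=\mu^+_{\La_N,h}(\s_0)$. For $1\le|x|\le N$ it lies between the numbers
$Y^\pm=\mu^\pm_{\La_{|x|-1},h}(\s_0)$, which do not depend on $g_x$. By the
Cauchy--Schwarz inequality,
\[
0\le\E[g_xX_N]=\E[g_x(X_N-Y^-)]\le2\,b_{|x|-1}^{1/2}.
\]
Letting $N\to\infty$ gives the bounds on $G$ and $K_p$. Differentiating the
Gaussian density gives
$\partial_H\E[X_N]=\theta^{-1}\sum_{x\in\La_N}\E[g_xX_N]$, and \eqref{fd}
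follows by dominated convergence.
\end{proof}

The next lemma shows that a small uniform field overcomes any boundary
condition. It holds for every realization of the disorder.

\begin{lem}\label{shift}
There is $L_0$, depending only on $d$ and a lower bound for $\beta$, with the
following property. For $L\ge L_0$, $\delta=L^{-1/2}$, every field $h$ and every
increasing $f:\{-1,1\}^{\La_{2L}}\to[0,1]$,
\[
\mu^+_{\La_{3L},h}(f)\le\mu^-_{\La_{3L},h+\delta}(f)+1/L .
\]
\end{lem}

\begin{proof}
Let $\s$ and $\s'$ have these two laws, so that $\tau=1$ outside $\La_{3L}$, and
condition on $s$. Let $D$ be the set of sites of $\La_{3L}$ joined to
$\La_{3L}^c$ by open edges. By \eqref{ES} the weight of $O$ is
\[
(e^{4\beta}-1)^{|O|}\,e^{-\beta\delta|D|}\prod_S2\cosh(\beta\delta|S|),
\]
where $S$ runs over the clusters contained in $\La_{3L}$. For $2L\le r\le3L$ put
$V_r=|D\cap\La_r|$. For $r<3L$ let $n_r$ be the number of open edges between
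$D\cap\La_r$ and $\La_r^c$. A site outside $\La_r$ has at most one neighbour in
$\La_r$, so $n_r\le V_{r+1}-V_r$. Set
\[
N=|\La_{3L}|,\qquad a=\frac{4\beta+3\log N}{2\beta\delta}.
\]

Fix $r$ and $n\ge1$, and suppose $n_r=n$ and $V_r>an$. Closing these $n$ edges
removes at least $V_r$ sites from $D$, and the removed sites form new clusters.
Since $2\cosh u\ge e^u$, the weight is multiplied by at least
$e^{-4\beta n+2\beta\delta V_r}\ge N^{3n}$. Each resulting configuration has at
most $N^n$ preimages. Hence $\PP(n_r=n,\ V_r>an)\le N^{-2n}$. Also $n_r=0$
forces $V_r=0$.

Summing over $n$ and $r$, we find that with probability at least $1-1/L$,
\[
V_{r+1}\ge(1+1/a)V_r\qquad\text{for all } 2L\le r<3L .
\]
In that case $V_{2L}\le N(1+1/a)^{-L}$. This is less than $1$ for $L\ge L_0$,
because $a\le CL^{1/2}\log L$.

If $V_{2L}=0$, all clusters which meet $\La_{2L}$ are contained in $\La_{3L}$.
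Given such a pair $(s,O)$, the field $\tau$ is stochastically dominated by
$-\tau$ on $\La_{2L}$. So the conditional mean of
$f(\s)-f(\s')=f(s+\tau)-f(s-\tau)$ is at most $0$.
\end{proof}

Apply Lemma \ref{shift} to the first copy and then to the second. We obtain, for
$L\ge L_0$ and any fields with $h^1+L^{-1/2}\le h\le h^2-L^{-1/2}$ on
$\La_{3L}$,
\begin{equation}\label{sandwich}
\PP_{\mu^+_{\La_{3L},h},\,\mu^-_{\La_{3L},h}}(A_L)\le
\PP_{\mu^+_{h^2},\,\mu^+_{h^1}}(A_L)+2/L .
\end{equation}

\section{Infinite volume covariant states}

Let $\mu$ be one of the states $\mu^\pm_h$, with correlation function $G$ and
moment $K_p<\infty$. Denote by $\CC_r$ the family of finite connected sets which
meet $\La_{2r}$ and have diameter at least $r$. The exponent $\kappa$ comes from
the following counting lemma.

\begin{lem}\label{count}
Let $\rho$ be a nonnegative function on finite connected sets such that
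\begin{equation}\label{rho}
\sum_{S\ni x,y}\rho(S)\le G(x-y)\qquad\text{for all }x\in\La_{3r},\ y\in\Z^d .
\end{equation}
Then $\sum_{S\in\CC_r}\rho(S)|S|^{1/2}\le CK_p\,r^{-\kappa}$.
\end{lem}

\begin{proof}
Let $S\in\CC_r$ and $x_0\in S\cap\La_{2r}$. For every integer $0\le j\le r/2$
there is $x_j\in S$ with $|x_j-x_0|=j$, and $x_j\in\La_{3r}$. For any $y$ we
have $|x_j-y|\ge\big|j-|y-x_0|\big|$, so
$\sum_j(1+|x_j-y|^p)\ge cr^{p+1}$. As $|S|\ge r$,
\[
\sum_{x\in S\cap\La_{3r}}\ \sum_{y\in S}(1+|x-y|^p)\ge c|S|\,r^{p+1}
\ge c|S|^{1/2}r^{p+\frac32}.
\]
Multiply by $\rho(S)$ and sum over $S\in\CC_r$. By \eqref{rho} the left-hand
side becomes at most $|\La_{3r}|K_p$.
\end{proof}

We write $\mu|_B$ for the marginal of $\mu$ on a finite set $B$, and
$\|\cdot\|$ for the $\ell^1$ norm of a signed measure on $\{-1,1\}^B$.

\begin{prop}[decoupling]\label{dec}
Let $r\ge1$, $B=\La_{2r}$, and let $B'$ be a finite subset of $\La_{3r}^c$. Then
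\begin{align}
\E\big[\PP_{\mu,\mu}(A_r)\big]&\le CK_p\,r^{-\kappa},\label{d1}\\
\E\big\|\mu|_{B\cup B'}-\mu|_B\otimes\mu|_{B'}\big\|&\le CK_p\,r^{-\kappa},
\label{d2}\\
\E\big\|\mu|_B-\E\big[\mu|_B\,\big|\,\BB_{\La_{3r}}\big]\big\|
&\le CK_p\,r^{-\kappa}.\label{d3}
\end{align}
\end{prop}

\begin{proof}
By symmetry we may take $\mu=\mu^+_h$. For each finite $U\subset\La_{3r}^c$ we
shall find $\rho$ which satisfies \eqref{rho} and
\begin{equation}\label{key}
\E\big\|\mu|_B-\E\big[\mu|_B\,\big|\,\BB_{U^c}\big]\big\|
\le\frac{\pi\theta}2\sum_{S\cap B\neq\emptyset}\rho(S)\,|S\cap U|^{1/2}.
\end{equation}
Only sets in $\CC_r$ contribute, so Lemma \ref{count} bounds the right-hand side
by $CK_pr^{-\kappa}$. Let $U$ increase to $\La_{3r}^c$. Since the $g_x$ are
independent, the conditional expectation in \eqref{key} converges in $L^1$ to
the one in \eqref{d3}. Thus \eqref{key} implies \eqref{d3}.

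\smallskip
{\em Positive temperature.} In finite volume, with both copies distributed
according to $\mu^+_{\La,h}$, we have $\tau=0$ outside $\La$. By \eqref{ES},
reversing the sign of any cluster preserves the law, and
\[
\mu^+_{\La,h}(\s_x;\s_y)=2\,\EE[\tau_x\tau_y]
=2\,\PP(x,y\text{ lie in the same cluster}).
\]
Connection inside a fixed box is a local event. Passing to the limit first in
$\La$ and then in the box, we get
\begin{equation}\label{conn}
2\beta\,\E\big[\PP_{\mu,\mu}(x,y\text{ lie in the same cluster})\big]\le G(x-y).
\end{equation}
As $G$ is summable, all clusters are almost surely finite. The event that a
given finite set is a cluster is also local, so the invariance under sign
reversal passes to $\PP_{\mu,\mu}$. Hence, given $(s,O)$, the signs $\tau_S$ are
independent and symmetric. By \eqref{conn}, condition \eqref{rho} holds for
\[
\rho(S)=2\beta\,\E\big[\PP_{\mu,\mu}(S\text{ is a cluster})\big].
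\]
By Lemma \ref{count}, the averaged probability that some cluster belongs to
$\CC_r$ is at most $CK_pr^{-\kappa}$. This gives \eqref{d1}.

Next reverse the signs of all clusters which meet $B'$. The new first copy has
law $\mu$ and equals $\s'$ on $B'$. It equals $\s$ on $B$ unless some cluster
belongs to $\CC_r$. This gives \eqref{d2}.

For $v$ supported in $U$, the state $\mu^+_{h+v}$ is $\mu$ reweighted by
$e^{\beta v\cdot\s}$, so it is smooth in $v$. Write $v(S)=\sum_{y\in S}v_y$. If
$f$ depends on the spins in $B$ and $|f|\le1$, then
\[
\frac{\rm d}{{\rm d}\lambda}\Big|_{\lambda=0}\mu^+_{h+\lambda v}(f)
=\beta\,\mu(f;v\cdot\s)=2\beta\,\EE\Big[f(\s)\sum_Sv(S)\tau_S\Big].
\]
A cluster disjoint from $B$ contributes zero, because reversing its sign does
not change $f(\s)$. So the derivative of $\mu|_B$ in the direction $v$ has norm
at most $2\beta\,\EE\sum_{S\cap B\ne\emptyset}|v(S)|$. Take
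$v=\theta g'\1_U$, where $g'$ is an independent copy of $g$. The mean of
$|v(S)|$ over $g'$ is at most $\theta|S\cap U|^{1/2}$. Now \eqref{key} follows
from \eqref{P1} in the Appendix.

\smallskip
{\em Zero temperature.} Here $\mu$ is almost surely a point mass
$\delta_{\s^+}$, so the left-hand sides of \eqref{d1} and \eqref{d2} vanish. Put
$W=\La_{3r}\cup U$ and fix the field outside $W$. We may assume that no
nontrivial finite integer combination of the $h_y$, $y\notin W$, is an integer.

For $\eta\in\{-1,1\}^W$ and $\La\supset W$, minimize $\mathcal H_\La$ with plus
boundary condition under the constraint $\s|_W=\eta$. The minimizer is unique
and does not depend on $h|_W$. As $\La$ grows it decreases to a configuration
$\s^\eta$. Write the minimal value as $e_\La(\eta)-h|_W\cdot\eta$. The
differences $e_\La(\eta)-e_\La(+)$ are bounded by $4d|W|$, so along a
subsequence they converge to numbers $e(\eta)$. Let $P_\eta\subset\R^W$ be the
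set of $g|_W$ for which $\eta$ minimizes $e(\eta)-h|_W\cdot\eta$. The $P_\eta$
are convex polyhedra with disjoint interiors, and they cover $\R^W$. In the
interior of $P_\eta$ we have $\s^+=\s^\eta$.

Suppose $F=P_\eta\cap P_{\eta'}$ has codimension one. Its normal is
$\eta'-\eta$, and we label the two sides so that $\eta'_x>\eta_x$ for some $x$.
Increasing $g_x$ across $F$ leads from $P_\eta$ to $P_{\eta'}$, so monotonicity
gives $\s^{\eta'}\ge\s^\eta$. Thus $\s^{\eta'}=\s^\eta+2\cdot\1_{S_F}$ for a set
$S_F$ which meets $W$, and the unit normal is
$n_F=|S_F\cap W|^{-1/2}\1_{S_F\cap W}$. Let $\gamma(F)>0$ be the integral of the
standard Gaussian density over $F$, and set
\[
\rho_F=\frac{2\gamma(F)}{\theta\,|S_F\cap W|^{1/2}} .
\]
Integrate by parts on each polyhedron and then average over the field outside
$W$. For $x\in W$ and $y\in\Z^d$ this gives
\begin{equation}\label{aval}
G(x-y)=\theta^{-1}\E[g_x\s^+_y]=\E\sum_F\rho_F\,\1\{x,y\in S_F\}.
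\end{equation}
Summing over $y$ shows that almost surely every $S_F$ is finite.

Each $S_F$ is also connected, as for the avalanches studied in \cite{DYZ}.
Indeed, for $g|_W\in F$ both $\s^\eta$ and $\s^{\eta'}$ are infinite volume
minimizers, by continuity. Let $S_i$ be the components of $S_F$. Flipping $S_i$
in $\s^\eta$ changes the energy by $2k_i-2\sum_{y\in S_i}h_y$, with $k_i$ an
integer. These changes are nonnegative and add up to zero, so each of them
vanishes on all of $F$. By our assumption on the field, $S_i$ must meet $W$.
Then $\1_{S_i\cap W}$ is normal to $F$, so $S_i\cap W=S_F\cap W$. Hence there is
only one component.

By \eqref{aval}, $\rho(S)=\E\sum_F\rho_F\1\{S_F=S\}$ satisfies \eqref{rho}. The
jump of $\mu|_B$ across $F$ has norm $2$ if $S_F$ meets $B$, and vanishes
otherwise. So \eqref{P2} in the Appendix bounds the left-hand side of
\eqref{key} by
\[
\frac\pi2\,\E\sum_{F:\,S_F\cap B\ne\emptyset}2\gamma(F)
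\Big(\frac{|S_F\cap U|}{|S_F\cap W|}\Big)^{1/2},
\]
which is the right-hand side of \eqref{key}.
\end{proof}

We now compare two ordered states with nearly the same magnetization.

\begin{prop}\label{ren}
Fix $\theta$. Let $\mu$ be one of $\mu^\pm_{H+\theta g}$ and $\mu'$ one of
$\mu^\pm_{H'+\theta g}$, with mean magnetizations $m$ and $m'$. Assume that
$\mu$ dominates $\mu'$ almost surely, and that both have $K_p\le K$, where
$1\le K<\infty$. Set $q(r)=\E[\PP_{\mu,\mu'}(A_r)]$. There are constants
$c_0,C_0$ such that, if
\begin{equation}\label{small}
m-m'\le c_0K^{-d/\kappa},
\end{equation}
then along the scales $r_k=7^k\lceil C_0K^{1/\kappa}\rceil$ we have
$q(r_k)\le\e_1/2$ for all $k\ge0$, and $q(r_k)\to0$.
\end{prop}

\begin{proof}
A monotone coupling gives
$\|\mu|_B-\mu'|_B\|\le\sum_{x\in B}(\mu(\s_x)-\mu'(\s_x))$. Together with
\eqref{d1},
\begin{equation}\label{init}
q(r)\le CKr^{-\kappa}+|\La_{2r}|(m-m').
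\end{equation}

A path which realizes $A_{7r}$ visits $\{|x|=7r\}$ and $\{|x|=14r\}$. So
$A_r(z)\cap A_r(z')$ occurs for some $z,z'\in r\Z^d$ with $|z|=7r$ and
$|z'|=14r$. The number of such pairs depends only on $d$, and the boxes
$z+\La_{3r}$ and $z'+\La_{3r}$ are disjoint. Put $X_z=\PP_{\mu,\mu'}(A_r(z))$.
By covariance and \eqref{d2}, applied to both states,
\[
\E\big[\PP_{\mu,\mu'}(A_r(z)\cap A_r(z'))\big]\le\E[X_zX_{z'}]+CKr^{-\kappa}.
\]
Define $\tilde X_z\in[0,1]$ like $X_z$, with the marginals of $\mu$ and $\mu'$
on $z+\La_{2r}$ replaced by their conditional expectations given
$\BB_{z+\La_{3r}}$. By \eqref{d3}, $\E|X_z-\tilde X_z|\le CKr^{-\kappa}$. The
variables $\tilde X_z$ and $\tilde X_{z'}$ are independent, so
$\E[X_zX_{z'}]\le q(r)^2+CKr^{-\kappa}$. We conclude that
\begin{equation}\label{rec}
q(7r)\le C_1\,q(r)^2+C_1Kr^{-\kappa}.
\end{equation}

Let $\e=\frac12\min(\e_1,1/C_1)$. Choose $C_0$ so large that for $r\ge r_0$ the
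terms containing $Kr^{-\kappa}$ in \eqref{init} and \eqref{rec} are at most
$\e/2$. Then choose $c_0$ so small that \eqref{small} implies
$|\La_{2r_0}|(m-m')\le\e/2$. Now $q(r_0)\le\e$, and by induction $q(r_k)\le\e$
for all $k$. Finally $\bar q=\limsup_kq(r_k)$ satisfies
$\bar q\le C_1\bar q^2\le\bar q/2$, so $\bar q=0$.
\end{proof}

\medskip
\noindent{\bf Proof of Theorem \ref{main}.}
By Remark \ref{lro} there are non-regular points. By Corollary \ref{reg}(i)
there is one, $(\theta_*,H_*)$, whose first coordinate is maximal. The first two
assertions follow from Corollary \ref{reg}.

Let $t>0$ be small, $\theta=\theta_*+t$, $\delta=t|\log t|$, and
\[
K=\max\Big(1,\sup_{|H-H_*|\le\delta}K_p(\theta,H)\Big)<\infty .
\]
Suppose that
\begin{equation}\label{contra}
2\delta K\le c_0K^{-d/\kappa}.
\end{equation}
Consider the states for the fields $h^2=H_*+\delta+\theta g$ and
$h^1=H_*-\delta+\theta g$. By \eqref{fd} their mean magnetizations differ by at
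most $2\delta K$, so Proposition \ref{ren} applies. By \eqref{contra},
$r_0\le C\delta^{-1/(d+\kappa)}\le t^{-2}$. Hence one of the scales $L=r_k$ lies
in $[t^{-2},7t^{-2}]$.

With probability tending to $1$ as $t\to0$, we have $|g_x|\le\frac12|\log t|$
for all $x\in\La_{3L}$. On this event the field $h=H_*+\theta_*g$ satisfies
$h^1+\delta/2\le h\le h^2-\delta/2$ on $\La_{3L}$, and
$\delta/2\ge t\ge L^{-1/2}$. By \eqref{sandwich},
\[
\pi_L(\theta_*,H_*)\le q(L)+2/L+o(1)\le\e_1/2+o(1).
\]
For small $t$ this contradicts Corollary \ref{reg}(i). So \eqref{contra} fails,
which means that $K\ge c\,\delta^{-\kappa/(d+\kappa)}$. Now \eqref{div} follows
from \eqref{Kxi}. \qed

\medskip
\noindent{\bf Proof of Theorem \ref{simon}.}
(i) We may assume that $K=\max(1,K_p^+,K_p^-)$ is finite. Suppose that
\eqref{small} holds for $\mu=\mu^+_h$ and $\mu'=\mu^-_h$. Condition on both
copies outside $\La_{2r}$ and use \eqref{arm}. This gives
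$\frac12(m^+-m^-)\le q(r)$ for every $r$. By Proposition \ref{ren}, $m^+=m^-$.

(ii) One implication is contained in Corollary \ref{reg}(ii). For the other, let
$E_n=\{H:K^+_p(\theta,H)\le n\}$, $n\ge1$. A subset of $\R$ has at most
countably many points which are isolated from the left or from the right.
Discard these points for every $E_n$, and discard the discontinuities of the
monotone function $m^+(\theta,\cdot)$. If $H$ remains and lies in $E_n$, there
are $H_1<H<H_2$ in $E_n$ with
$m^+(\theta,H_2)-m^+(\theta,H_1)\le c_0n^{-d/\kappa}$. Apply Proposition
\ref{ren} to the plus states at $H_2$ and $H_1$. For large $k$, \eqref{sandwich}
gives $\pi_{r_k}(\theta,H)\le q(r_k)+2/r_k<\e_1$. By Lemma \ref{fsc}, the point
$(\theta,H)$ is regular. \qed

\medskip
\noindent{\bf Proof of Theorem \ref{zero}.}
The bounds on $\theta_c$ follow from Remark \ref{lro} and Theorem \ref{main}.
Assume that $\xi_p^+(\theta,0)$ is bounded near $\theta_c$. By \eqref{Kxi}, so
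is $K_p^\pm(\theta,0)$. By Theorem \ref{simon}(i), near $\theta_c$ the value
$m^+(\theta,0)$ is either zero or larger than a fixed positive constant. As a
decreasing limit of continuous functions, $m^+$ is upper semicontinuous. Hence
$m^+(\theta_c,0)>0$.

Take $\theta_n>\theta_c$ tending to $\theta_c$, and let
$\mu_n=\mu^+_{\theta_ng}$, so that $\E[\mu_n(\s_0)]=0$. Let $f$ be an increasing
local function. By \eqref{d3}, $\mu_n(f)$ is approximated in $L^1$, uniformly in
$n$, by $\E[\mu_n(f)|\BB_{\La_{3r}}]$ as $r\to\infty$. For fixed $r$ these are
uniformly bounded increasing functions of finitely many variables. They are
bounded in $BV_{\rm loc}$, and hence precompact in $L^1$ of the Gaussian
measure. So $\{\mu_n(f)\}_n$ is precompact in $L^1$.

Increasing local functions span all local functions. By a diagonal argument, a
subsequence of $\mu_n$ converges weakly, almost surely, to a measure $\mu^0$.
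Covariance and the Gibbs property pass to the limit, so $\mu^0$ is a covariant
state at $(\theta_c,0)$ with $\E[\mu^0(\s_0)]=0$. For $\beta=\infty$ it is a
limit of point masses at minimizers, and so is itself a point mass at a
minimizer.

By \eqref{d2} and \eqref{d3} with $r=\lfloor|x|/7\rfloor$, we have
$|\E[\mu_n(\s_0\s_x)]|\le C|x|^{-\kappa}$ for $|x|\ge7$, uniformly in $n$. Let
$M_N$ be the average of $\s$ over $\La_N$. It follows that
$\E[\mu^0(M_N^2)]\to0$, so $\liminf_N\mu^0(M_N^2)=0$ almost surely. On the other
hand, by the ergodic theorem,
\[
\mu^\pm_h(M_N^2)\ge\mu^\pm_h(M_N)^2\longrightarrow m^+(\theta_c,0)^2>0
\qquad\text{almost surely.}
\]
Thus $\mu^0$ is almost surely not a mixture of $\mu^+_h$ and $\mu^-_h$. \qed

\section{Appendix}

Proposition \ref{dec} uses the following form of the Maurey--Pisier inequality
\cite{Pi}. We include the short proof, since we also need it for piecewise
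constant functions.

\begin{thm}
Let $U\subset W$ be finite sets and let $g,g'$ be independent standard Gaussian
vectors in $\R^W$. Let $\Phi$ be a bounded map from $\R^W$ to a finite
dimensional normed space, and put
$I=\E\big\|\Phi(g)-\E\big[\Phi(g)\,\big|\,g|_{W\setminus U}\big]\big\|$.
\begin{itemize}
\item If $\Phi$ is $C^1$ with bounded derivatives, then
\begin{equation}\label{P1}
I\le\frac\pi2\,\E\Big\|\sum_{y\in U}g'_y\,\partial_y\Phi(g)\Big\| .
\end{equation}
\item If $\Phi$ is constant in the interior of each cell of a finite partition
into convex polyhedra, then
\begin{equation}\label{P2}
I\le\frac\pi2\sum_F\gamma(F)\,\|J_F\|\,\Big(\sum_{y\in U}n_F(y)^2\Big)^{1/2}.
\end{equation}
Here $F$ runs over the intersections of two cells which have codimension one,
$n_F$ is the unit normal, $J_F$ is the jump of $\Phi$, and $\gamma(F)$ is the
integral of the Gaussian density over $F$.
\end{itemize}
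\end{thm}

\begin{proof}
Let $g^a=g\cos a+g'\sin a$ on $U$ and $g^a=g$ elsewhere. By Jensen's inequality,
\[
I\le\E\|\Phi(g^0)-\Phi(g^{\pi/2})\|
\le\int_0^{\pi/2}\E\Big\|\frac{\rm d}{{\rm d}a}\Phi(g^a)\Big\|\,{\rm d}a .
\]
For each $a$ the pair $(g^a,\frac{\rm d}{{\rm d}a}g^a)$ has the law of
$(g,g'\1_U)$. This gives \eqref{P1}.

In the second case the distributional derivative of $\Phi$ in a direction $v$ is
$\sum_FJ_F\,(v\cdot n_F)\,\lambda_F$, where $\lambda_F$ is surface measure on
$F$. Apply \eqref{P1} to the convolution of $\Phi$ with a Gaussian kernel of
variance $\e$. This yields \eqref{P2} for the convolution, with $\gamma(F)$
computed from the Gaussian density of variance $1+\e$. Let $\e\to0$.
\end{proof}

\end{document}
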